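# The Banach–Mazur radius of the cube and the sharp Dvoretzky–Rogers factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest Banach–Mazur distance from an $n$-dimensional real normed space to $\ell_\infty^n$ has order $n^{2/3}(\log n)^{-1/6}$. Both the upper and the lower bound are new. We also show that the optimal constant in the proportional Dvoretzky–Rogers factorization has order $\varepsilon^{-1/2}$, and we determine its order in every codimension.

## 1. Introduction

All spaces are real. The notations $\lesssim,\gtrsim,\asymp$ hide universal constants.

### Distance to the cube

Let $\mathcal R_n$ be the maximum of the Banach–Mazur distance $d(E,\ell_\infty^n)$ over all $n$-dimensional normed spaces $E$. By duality, it is also the maximum of $d(E,\ell_1^n)$. The problem of evaluating $\mathcal R_n$ goes back to Grünbaum [Gr] and Pełczyński.

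Bourgain and Szarek [BS] proved $\mathcal R_n=o(n)$. Szarek and Talagrand [ST] obtained $O(n^{7/8})$, and Giannopoulos [G1] obtained $O(n^{5/6})$. Szarek [S] proved the lower bound $c\sqrt n\log n$. The lower exponent was raised to $5/9$ by Tikhomirov [T], and then to $4/7$ [F1] and $5/8$ [F2, H]. The best previous bounds are
$$\frac{c\,n^{2/3}}{(\log n)^{5/6}}\le \mathcal R_n\le 2n^{2/3},$$
due respectively to Friedland [F3] and to Friedland, Naor and Youssef [FNY]. We show that neither is sharp, and we close the gap.

**Theorem 1.** For $n\ge2$,
$$\mathcal R_n\asymp \frac{n^{2/3}}{(\log n)^{1/6}}.$$

### Dvoretzky–Rogers factorization

Let $D_k(E)$ be the least $D$ for which there are $y_1,\dots,y_k$ in the unit ball of $E$ and an operator $V:E\to\ell_2^k$ with $Vy_i=e_i$ and $\|V\|\le D$. Put $D(n,k)=\sup_{\dim E=n}D_k(E)$. By duality, $D(n,k)$ is the least $D$ such that every $n$-dimensional space contains vectors $x_1,\dots,x_k$ with
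$$\max_i|a_i|\le\Big\|\sum_i a_ix_i\Big\|\le D\Big(\sum_i a_i^2\Big)^{1/2}\qquad(a\in\mathbb R^k).$$

Bourgain and Szarek [BS] proved that $D(n,\lceil(1-\varepsilon)n\rceil)\le C(\varepsilon)$. The successive bounds on $C(\varepsilon)$ were of order $\varepsilon^{-2}$ [ST], $\varepsilon^{-3/2}$ [G1] and $\varepsilon^{-1}$ [G2]. To our knowledge, the last had not been improved. Szarek [S] showed that the exponent is at least $1/10$. Youssef [Y] reproved the bound $\varepsilon^{-1}$ and records the optimal dependence as an open problem.

**Theorem 2.** Put $r_n=n^{2/3}(\log n)^{1/3}$. For $n\ge2$ and $0\le r<n$,
$$D(n,n-r)\asymp\sqrt{\frac{n}{r+r_n}}.$$
In particular, the optimal $C(\varepsilon)$ has order $\varepsilon^{-1/2}$, and $D(n,n)\asymp(n/\log n)^{1/6}$.

### Method and credits

Section 2 follows the strategy of Naor and Youssef [NY] for restricted invertibility: choose vectors of maximal volume, then select subsets through dyadic scales with summable losses. Their iteration comes from [G2]. We use maximality of the volume to control every coordinate projection of the unit ball, so that it can be used again at each scale. Repeated halving and least-squares recovery are familiar from sampling theory [NOU, DKU].

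Section 3 extends the resulting system to a basis. The logarithmic gain adapts Lupanov's method [L] for saving a logarithm in the circuit size of a dense matrix. A remaining defect of low rank is repaired by the completion argument of [FNY].

Section 4 uses Gluskin's random polytopes [Gl] and Maurey's empirical method. The passage to inverse traces, and the use of linear constraints to simplify variations of an inverse, appear in [F3]. The new ingredient is a random sparsification that controls a weighted resolvent from both sides.

### Notation

The space $E$ has norm $\|\cdot\|$ and unit ball $K$. The Euclidean norm is $|\cdot|$, and $x_S$ is the restriction of $x$ to the coordinates in $S$. When $E$ is identified with $\mathbb R^n$, we put $\mathcal C=\operatorname{conv}\{xx^T:x\in K\}$. For a matrix $X$ with columns $x_i\in E$, we put
$$N(X)=\Big(\sum_i\|x_i\|^2\Big)^{1/2}.$$
This is a norm. By Cauchy–Schwarz, $N(XB)\le N(X)\|B\|_{\rm HS}$.

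## 2. The proportional factorization

**Proposition 3.** There is a universal $C_0$ such that $D_{n-r}(E)\le C_0\sqrt{n/r}$ whenever $1\le r<n=\dim E$.

We need a halving lemma with leading constant exactly $1/2$. Results of this type are known (see [XX]). We include a proof by the barrier method of [BSS].

**Lemma 4.** Let $s$ be even and $0<\theta<1/4$. Let $F\subset\mathbb R^s$ be a subspace of dimension $d\le\theta^2s$. Then there is $S\subset[s]$ with $|S|=s/2$ such that $|u_S|^2\ge(\frac12-2\theta)|u|^2$ for all $u\in F$.

*Proof.* Assume $d\ge1$. Let $v_i\in F$ be the orthogonal projection of $e_i$, so that $\sum_i v_iv_i^T$ is the identity on $F$. All operators in this proof act on $F$. Put
$$\phi=\theta s,\qquad h=\frac1{s-\phi},\qquad \ell_t=(t-\phi)h-\frac d\phi .$$
Then $\ell_{s/2}\ge\frac12-2\theta>0$. It suffices to construct sets $S_t$ of size $t$, for $t=s,s-1,\dots,s/2$, such that $A_t=\sum_{i\in S_t}v_iv_i^T$ satisfies
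$$A_t\succ\ell_tI,\qquad \operatorname{tr}(A_t-\ell_tI)^{-1}\le\phi .$$
This holds for $S_s=[s]$.

Given $S_t$ with $t>s/2$, put $\ell=\ell_{t-1}$, $B=(A_t-\ell I)^{-1}$ and $g=\phi-\operatorname{tr}B$. The eigenvalues $b_j$ of $B$ satisfy $0<hb_j<1$ and $\sum_j b_j/(1-hb_j)\le\phi$. The inequality $b/(1-hb)\ge b+hb^2$ and Jensen's inequality give, respectively,
$$g\ge h\operatorname{tr}B^2,\qquad g\ge \frac{h\phi}{d}\operatorname{tr}B .$$
Therefore
$$\begin{aligned}\sum_{i\in S_t}\Big(\frac{v_i^TB^2v_i}{g}+v_i^TBv_i\Big)&=\frac{\operatorname{tr}B+\ell\operatorname{tr}B^2}{g}+d+\ell\operatorname{tr}B\\&\le\Big(\ell+\frac d\phi\Big)\Big(\frac1h+\phi\Big)=\frac{(t-1-\phi)s}{s-\phi}<t.\end{aligned}$$
Remove an index $i$ whose summand is less than $1$. Since $v_i^TBv_i<1$, we have $A_{t-1}\succ\ell I$. By the Sherman–Morrison formula,
$$\operatorname{tr}(A_{t-1}-\ell I)^{-1}=\operatorname{tr}B+\frac{v_i^TB^2v_i}{1-v_i^TBv_i}\le\operatorname{tr}B+g=\phi.\qquad\square$$

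*Proof of Proposition 3.* Choose $n$ vectors of $K$ spanning a parallelepiped of maximal volume, and take them as the coordinate basis $e_1,\dots,e_n$. Every minor of a matrix with columns in $K$ then has absolute value at most $1$. Indeed, up to sign, it is the determinant of those columns completed by suitable vectors $e_i$.

Choose $p$ with $n\le2^pr<2n$, and append zero coordinates so that $K\subset\mathbb R^{2^pr}$. The bound on minors persists.

*Claim.* For every coordinate set $S$ of size $s\geq 1$ and every $\theta>0$, there is a subspace $F\subset\mathbb R^S$ with $\dim F\le\theta^2s$ and
$$\operatorname{dist}(x_S,F)\le\sqrt e/\theta\qquad(x\in K).$$

To see this, let $j=\lfloor\theta^2s\rfloor+1$. Choose $z_1,\dots,z_j\in\{x_S:x\in K\}$ successively, each at maximal distance $h_i$ from the span of its predecessors. Then $h_1\ge\dots\ge h_j$. By Cauchy–Binet,
$$h_j^{2j}\le\det\big(\langle z_a,z_b\rangle\big)_{a,b\le j}\le\binom sj\le(es/j)^j.$$
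So $F=\operatorname{span}(z_1,\dots,z_{j-1})$ proves the claim.

Put $\theta_l=\frac1{4(l+1)^2}$ and $S_p=[2^pr]$. For $l=p,\dots,1$, apply the claim to $S_l$ and $\theta_l$, obtaining $F_l$. Lemma 4 then gives $S_{l-1}\subset S_l$ of half the size.

Restriction to $S_{l-1}$ is injective on $F_l$. Compose its inverse with the orthogonal projection onto its range. This gives a map $R_l:\mathbb R^{S_{l-1}}\to F_l$ with
$$R_lu_{S_{l-1}}=u\quad(u\in F_l),\qquad \|R_l\|_{\rm op}^2\le\frac{2}{1-(l+1)^{-2}}<4.$$
Consequently $|x_{S_l}-R_lx_{S_{l-1}}|\le3\sqrt e/\theta_l$ for $x\in K$. Since $\prod_{l\ge1}(1-(l+1)^{-2})=\frac12$, we also have $\|R_p\cdots R_{l+1}\|_{\rm op}\le2^{(p-l+1)/2}$.

Let $R=R_p\cdots R_1$. Telescoping gives, for $x\in K$,
$$|x-Rx_{S_0}|\le\sum_{l=1}^p2^{(p-l+1)/2}\cdot12\sqrt e\,(l+1)^2\le C_0\sqrt{n/r}.$$
Since $|S_0|=r$, we can choose $\sigma\subset[n]\setminus S_0$ of size $n-r$. The map $Vx=(x-Rx_{S_0})_\sigma$ has norm at most $C_0\sqrt{n/r}$, and $Ve_i=e_i$ for $i\in\sigma$. $\square$

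## 3. The upper bound for full bases

**Proposition 5.** If $\dim E=n\ge2$, then $D_n(E)\lesssim\sqrt{n/r_n}$.

Since $D_k(E)\le D_n(E)$, Propositions 3 and 5 give the upper bound in Theorem 2. Since $d(E,\ell_1^n)\le\sqrt n\,D_n(E)$, Proposition 5 gives the upper bound in Theorem 1.

We first prove three lemmas. The first represents the missing $r$ directions as averages over $K$.

**Lemma 6.** Let $1\le r<n$, $\delta=r^2/n$ and $C_1=1+C_0^2$. There are an identification $E=\mathbb R^{n-r}\oplus\mathbb R^r$ and a finitely valued random vector $z=(z',z'')\in K$ such that $e_1,\dots,e_{n-r}\in K$ and
$$|x|^2\le C_1n/r\quad(x\in K),\qquad \delta\,\mathbb E\,z(z'')^T=\begin{pmatrix}0\\ I_r\end{pmatrix}.$$

*Proof.* Proposition 3 gives coordinates $x=(x',x'')$ in which $e_1,\dots,e_{n-r}\in K$ and $|x'|^2\le C_0^2n/r$ on $K$. Among block matrices $\Sigma\in\delta\mathcal C$ with $\Sigma_{22}\succ0$, maximize
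$$\Phi(\Sigma)=\log\det\Sigma_{22}+\operatorname{tr}\big(\Sigma_{11}-\Sigma_{12}\Sigma_{22}^{-1}\Sigma_{21}\big).$$
The second term lies in $[0,C_0^2r]$, so a maximizer $\Sigma$ exists by compactness.

Change coordinates by
$$(x',x'')\mapsto\big(x'-\Sigma_{12}\Sigma_{22}^{-1}x'',\ \Sigma_{22}^{-1/2}x''\big).$$
This fixes $e_1,\dots,e_{n-r}$, preserves the Schur complement in the second term of $\Phi$, and changes the first term by a constant. In the new coordinates,
$$\Sigma_{12}=0,\qquad\Sigma_{22}=I_r,\qquad\operatorname{tr}\Sigma\le C_1r.$$
The derivative of $\Phi$ at $\Sigma$ is now the trace. Maximality in the direction $\delta xx^T-\Sigma$ gives $\delta|x|^2\le C_1r$ for $x\in K$. Finally, write $\Sigma=\delta\,\mathbb Ezz^T$. $\square$

The next lemma is a variant of the argument of [FNY].

**Lemma 7.** Suppose $|x|^2\le T$ on $K\subset\mathbb R^n$. Let $X$ be an $n\times n$ matrix with at most $d$ singular values less than $1$, where $d\ge1$. Then there is an invertible $Y$ with
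$$N(Y)\le N(X)+d\sqrt{2/T},\qquad |Y^{-1}x|^2\le2T\quad(x\in K).$$

*Proof.* Let $\Sigma\in(d/T)\mathcal C$ maximize the determinant of $M=XX^T+\Sigma$. Then $M\succ0$, and the first-order condition gives
$$(d/T)\,x^TM^{-1}x\le\operatorname{tr}(\Sigma M^{-1})\qquad(x\in K).$$
Let $\Pi$ be the spectral projection of $XX^T$ for $[0,1)$, so that $M+\Pi\succeq I$. The matrix $\Sigma^{1/2}(M^{-1}-(M+\Pi)^{-1})\Sigma^{1/2}$ lies between $0$ and $I$ and has rank at most $d$. Hence
$$\operatorname{tr}(\Sigma M^{-1})\le d+\operatorname{tr}\Sigma\le2d .$$
Thus $x^TM^{-1}x\le2T$ on $K$.

Write $\Sigma=ZZ^T$ with $N(Z)^2\le d/T$. Take a polar decomposition $M^{-1/2}X=QO$, where $O$ is orthogonal and $Q=(I-M^{-1/2}\Sigma M^{-1/2})^{1/2}$. Put $Y=M^{1/2}O$. Then $YY^T=M$, and
$$Y-X=M^{1/2}(I-Q^2)(I+Q)^{-1}O=Z\cdot Z^TM^{-1/2}(I+Q)^{-1}O.$$
Therefore $N(Y-X)^2\le (d/T)\operatorname{tr}(\Sigma M^{-1})\le2d^2/T$. $\square$

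**Lemma 8.** For every $n\times n$ matrix $Y$, there is an orthogonal $O$ such that all columns of $YO$ have norm at most $4N(Y)/\sqrt n$ in $E$.

*Proof.* Normalize so that $N(Y)^2=n$. For each column with $\|y_i\|>1$, let $b_i$ be the largest power of two not exceeding $\|y_i\|^2$. Since $\sum b_i\le n$, we can form disjoint groups, each consisting of one such $y_i$ and $b_i-1$ columns of norm at most $1$.

Index a group of size $b$ by the orthonormal Haar basis of $\mathbb R^b$, assigning the long column to the constant vector. Replace its columns $(y_h)_h$ by $\sum_h h(t)y_h$, $t\in[b]$. This is an orthogonal change. Each new column has norm at most $\sqrt2+\sum_{l\ge1}2^{-l/2}<4$. $\square$

*Proof of Proposition 5.* A basis of maximal volume gives $D_n(E)\le\sqrt n$, so we may assume that $n$ is large. Put
$$L=\lfloor\tfrac1{100}\log_2n\rfloor,\qquad P=32^L\le n^{1/20}.$$
Choose a multiple $r$ of $L$ with $r_n\le r\le2r_n$. Then $r^3\asymp n^2L$ and $P^4r\le n$.

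Apply Lemma 6 and put $g=\sqrt\delta\,z''$. Then $\mathbb Egg^T=I_r$ and $|g|^2\le C_1r$.

**Step 1: rounding in blocks.** Split $g$ into $r/L$ blocks $g_\beta\in\mathbb R^L$. For each block, let $\nu$ be the least power of two that is at least $\max(1,|g_\beta|/\sqrt L)$. Given $z$, round the coordinates of $g_\beta$ independently and without bias to adjacent multiples of $\nu$. Call the result $\hat g_\beta$.

The conditional covariance is at most $\nu^2I_L/4$, and $\mathbb E\nu^2\le8$. Hence
$$\mathbb E[\hat g_\beta\mid z]=g_\beta,\qquad I_L\preceq\mathbb E\hat g_\beta\hat g_\beta^T\preceq3I_L .$$
The vector $\hat g_\beta/\nu$ is integral and has $\ell_1$-norm at most $2L$. There are at most $2^L\binom{3L}{L}\le16^L$ such vectors. The number of values of $\nu$ is $O(\log n)$, hence at most $2^L$. So $\hat g_\beta$ takes at most $P$ values.

**Step 2: a cheap factorization of the missing directions.** Consider the pairs $(\beta,\omega)$ with $p_{\beta\omega}=\mathbb P(\hat g_\beta=\omega)>0$. Let $q\le Pr$ be their number. Define an $n\times q$ matrix $W$ and a block-diagonal $q\times r$ matrix $U$ as follows.

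- Column $(\beta,\omega)$ of $W$ is $\sqrt{\delta p_{\beta\omega}}\;\mathbb E[z\mid\hat g_\beta=\omega]$.
- Row $(\beta,\omega)$ of $U$ is $\sqrt{p_{\beta\omega}}\,\omega^T$ in block $\beta$, and zero elsewhere.

By Step 1 and Lemma 6,
$$WU=\sqrt\delta\,\mathbb Ezg^T=\begin{pmatrix}0\\ I_r\end{pmatrix},\qquad I_r\preceq U^TU\preceq3I_r. \tag{1}$$
Conditional expectations of $z$ lie in $K$. Each block therefore contributes at most $\delta$ to $N(W)^2$, and
$$N(W)^2\le\frac{\delta r}{L}=\frac{r^3}{nL}\lesssim n. \tag{2}$$
This is where the logarithm is gained.

The matrix $W$ factors through $L_2$ of the probability space. The first factor sends the basis vectors to the normalized indicators of the events $\{\hat g_\beta=\omega\}$, and has squared Hilbert–Schmidt norm $q$. The second factor is $f\mapsto\sqrt\delta\,\mathbb E[fz]$, and has squared Hilbert–Schmidt norm $\delta\,\mathbb E|z|^2\le C_1r$.

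So the nuclear norm of $W$ is at most $r\sqrt{C_1P}$, and at most $r\sqrt{C_1/P}\le r/L$ of its singular values exceed $P$. There is thus a subspace $F\subset\mathbb R^n$ with
$$\operatorname{codim}F\le r/L,\qquad |W^Tu|\le P|u|\quad(u\in F). \tag{3}$$

**Step 3: reduction to $n$ vectors.** Choose a block-diagonal $(q-r)\times q$ matrix $H$ with orthonormal rows and $HU=0$. Each column of $H$ has at most $P$ nonzero entries, so its $\ell_1$-norm is at most $\sqrt P$.

Write $u=(u_1,u_2,u_3)\in\mathbb R^{q-r}\oplus\mathbb R^{n-q}\oplus\mathbb R^r$, and define an $n\times n$ matrix $X$ by
$$X^Tu=\big(W^Tu+2P\,H^Tu_1,\ u_2\big).$$
Since $e_1,\dots,e_{n-r}\in K$, estimate (2) gives
$$N(X)\le N(W)+2P\sqrt{Pq}+\sqrt n\lesssim\sqrt n .$$

Let $u\in F$ and $a=|X^Tu|$. Clearly $|u_2|\le a$. By (1), applying $U^T$ to the first component of $X^Tu$ gives $u_3$, so $|u_3|\le\sqrt3\,a$. By (3), $2P|u_1|\le a+P|u|$. Together these estimates give $|u|\le7a$. Thus $7X$ has at most $r/L$ singular values less than $1$.

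**Step 4: completion.** Apply Lemma 7 to $7X$, with $d=r/L$ and $T=C_1n/r$. We obtain an invertible $Y$ with
$$N(Y)\lesssim\sqrt n+\frac rL\sqrt{\frac rn}\lesssim\sqrt n,\qquad |Y^{-1}x|^2\lesssim \frac nr\quad(x\in K).$$
Lemma 8 makes all columns of norm $O(1)$ without changing $|Y^{-1}x|$. Hence $D_n(E)\lesssim\sqrt{n/r}$. $\square$

## 4. The lower bounds

Since $\mathcal R_n\ge1$ and $D(n,k)\ge1$, we may assume that $n$ is large. Let $m=100n$, and let $\Gamma$ be an $n\times m$ standard Gaussian matrix with columns $\gamma_j$. With probability $1-o(1)$,
$$\|\Gamma\|_{\rm op}\le12\sqrt n,\qquad \frac1m\sum_j|\langle v,\gamma_j\rangle|\ge\frac{|v|}2\quad(v\in\mathbb R^n). \tag{4}$$
Both estimates are standard. For the second, symmetrization and contraction give
$$\mathbb E\sup_{|v|=1}\Big(\sqrt{2/\pi}-\frac1m\sum_j|\langle v,\gamma_j\rangle|\Big)\le2\sqrt{n/m}=\frac15 .$$
The supremum is $m^{-1/2}$-Lipschitz in $\Gamma$, so Gaussian concentration applies.

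Call an $m\times n$ matrix $A$ with columns $a_i$ *admissible* if $\sum_i\|a_i\|_1^2\le n$. Write $\operatorname{nnz}(A)$ for its number of nonzero entries.

**Proposition 9.** There are universal $c_2,C_2>0$ with the following property. Fix $\lambda$ with $C_2r_n^2/n\le\lambda\le n$. With probability $1-o(1)$, every admissible $A$ satisfies
$$\operatorname{tr}(\Gamma AA^T\Gamma^T+\lambda I)^{-1}\ge c_2\sqrt{n/\lambda}.$$

Here and below, the $o(1)$ terms do not depend on $\lambda$. We first prove an inequality that is effective for sparse $A$, and then sparsify.

### 4.1. Sparse matrices

**Lemma 10.** Let $\Xi$ be an $n\times p$ standard Gaussian matrix with columns $g_j$. Let $F$ be a fixed matrix with $p$ rows, and let $\lambda>0$. For $J\subset[p]$, let $\Pi_J$ be the orthogonal projection onto $\{b:(Fb)_J=0\}$, and put
$$M_J=\Xi F\Pi_JF^T\Xi^T+\lambda I,\qquad M=M_\emptyset .$$
For each integer $s\ge1$, with probability at least $1-2^pe^{-s^2}$, fewer than $s$ indices $j$ violate
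$$\lambda\,g_j^TM_{\{j\}}^{-1}g_j\le2\lambda\operatorname{tr}M^{-1}+6s .$$

*Proof.* Fix $J$ with $|J|=s$, and put $B=\lambda M_J^{-1}$. Then $0\preceq B\preceq I$, and $B$ is independent of $(g_j)_{j\in J}$. Since $M-M_J$ is positive semidefinite of rank at most $s$,
$$\operatorname{tr}B\le\lambda\operatorname{tr}M^{-1}+s.$$
Conditionally on $B$, we have $\mathbb E\exp(g_j^TBg_j/4)\le\exp(\operatorname{tr}B/2)$ for $j\in J$. So, except with probability $e^{-s^2}$,
$$\sum_{j\in J}g_j^TBg_j\le2s\operatorname{tr}B+4s^2 .$$
Since $M_J\preceq M_{\{j\}}$ for $j\in J$, some $j\in J$ then satisfies the required bound. Take a union bound over $J$. $\square$

Let $\mathcal W=\{w\in\mathbb Z_{\ge0}^m:\sum_jw_j\le2m\}$. For $w\in\mathcal W$, put
$$\Lambda_w=\lambda I+\frac\lambda m\sum_jw_j\gamma_j\gamma_j^T,$$
$$G_w(A)=(\Gamma AA^T\Gamma^T+\Lambda_w)^{-1},\qquad\rho_w(A)=\operatorname{tr}\big(\Lambda_wG_w(A)\big).$$

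**Lemma 11.** Fix $\lambda\in[1,n]$. With probability $1-o(1)$, all admissible $A$ and all $w\in\mathcal W$ satisfy
$$\sqrt{n\lambda}+\rho_w(A)\lesssim\lambda\operatorname{tr}G_w(A)+\sqrt{(n+\operatorname{nnz}(A))\log n}. \tag{5}$$

*Proof.* First fix $A$, $w$ and $s$, and abbreviate $G=G_w(A)$ and $\rho=\rho_w(A)$. We apply Lemma 10 twice.

For the first application, take $\Xi=\Gamma$ and $F=[A,\ \operatorname{diag}(\sqrt{\lambda w_j/m})]$. Then $G=M^{-1}\preceq M_{\{j\}}^{-1}$. In the identity
$$\rho=\lambda\operatorname{tr}G+\sum_j\frac{\lambda w_j}m\gamma_j^TG\gamma_j ,$$
every term of the sum is at most $1$. Use this for the exceptional indices and Lemma 10 for the rest. We get
$$\rho\le5\lambda\operatorname{tr}G+13s. \tag{6}$$

For the second application, put $X=\Gamma A$. Since $X$ is square and $\Lambda_w\succeq\lambda I$,
$$\rho=\operatorname{tr}(I+X^T\Lambda_w^{-1}X)^{-1}\ge\rho_0:=\lambda\operatorname{tr}(XX^T+\lambda I)^{-1}.$$
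The singular value decomposition of $A$ gives $XX^T=\sum_{i\le n}\sigma_i^2g_ig_i^T$, where the $g_i$ are independent standard Gaussian vectors and $\sum_i\sigma_i^2\le n$. At least $n/2$ indices have $\sigma_i^2\le2$. Apply Lemma 10 to these $g_i$, with $F=\operatorname{diag}(\sigma_i)$. By Sherman–Morrison,
$$\rho_0=\sum_i\frac1{1+\sigma_i^2g_i^TM_{\{i\}}^{-1}g_i}\ge\frac{n/2-s}{1+(4\rho_0+12s)/\lambda}.$$
Hence $y=\rho_0+s$ satisfies $n/2\le y+6y^2/\lambda$. As $\lambda\le n$, this forces $y\ge\sqrt{n\lambda}/5$. Combining this with (6), we obtain
$$\sqrt{n\lambda}+\rho\le30\lambda\operatorname{tr}G+83s,$$
except with probability $2^{m+1}e^{-s^2}$.

We have $|\mathcal W|\le8^m$. There are at most $n^{8t}$ admissible matrices with entries in $n^{-4}\mathbb Z$ and $t$ nonzero entries. Take $s=\lceil3\sqrt{(n+t)\log n}\,\rceil$. A union bound over $t$, $A$ and $w$ proves (5) for all these matrices.

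For a general admissible $A$, round its entries toward zero to $n^{-4}\mathbb Z$. This preserves admissibility and does not increase $\operatorname{nnz}(A)$. By (4), it changes $G_w(A)^{-1}\succeq I$ by $O(n^{-3/2})$ in operator norm. So $\operatorname{tr}G_w$ and $\rho_w$ change by factors of at most $2$. $\square$

### 4.2. Sparsification with two-sided control

In the next lemma, $\Gamma$ may be any fixed $n\times m$ matrix.

**Lemma 12.** Let $\Lambda\succ0$, and write $G(A)=(\Gamma AA^T\Gamma^T+\Lambda)^{-1}$. Given an $m\times n$ matrix $A$, put
$$B_i=\|a_i\|_1\sum_j|A_{ji}|\gamma_j\gamma_j^T.$$
There is a random $m\times n$ matrix $A'$ with $\|a_i'\|_1=\|a_i\|_1$ for all $i$, such that

1. $\mathbb E\,G(A')\preceq2G(A)$;
2. $\mathbb E\operatorname{tr}(\Lambda G(A'))\ge\frac12\operatorname{tr}(\Lambda G(A))$;
3. $\mathbb E\operatorname{nnz}(A')\le2n+44\sum_i\operatorname{tr}(B_iG(A))$.

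*Proof.* We replace the columns one at a time. A zero column is replaced by itself.

**One replacement.** Let $G$ be the current inverse, let $a=a_i\ne0$ be a column not yet replaced, and put $x=\Gamma a$. Fix $\epsilon>0$.

The vector $x$ is the mean of $y_j=\|a\|_1\operatorname{sgn}(A_{ji})\gamma_j$ under the probabilities $p_j=|A_{ji}|/\|a\|_1$. Consider the polytope of probability vectors $p'$ on the support of $a$ satisfying
$$\sum_jp_j'\,y_j^TGx=x^TGx .$$
It contains $p$, and its vertices have at most two nonzero coordinates. Express $p$ as the mean of a random vertex. Let $p'$ be the average of $t=1+\lfloor\operatorname{tr}(B_iG)/\epsilon\rfloor$ independent copies of this vertex. Replace $a$ by the vector $a'$ with entries $\|a\|_1\operatorname{sgn}(A_{ji})p_j'$.

The new column has the same $\ell_1$-norm and at most $2+2\operatorname{tr}(B_iG)/\epsilon$ nonzero entries. The increment $\zeta=\Gamma(a'-a)$ satisfies
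$$\mathbb E\zeta=0,\qquad\zeta^TGx=0,\qquad\mathbb E\,\zeta^TG\zeta\le\frac1t\sum_jp_j\,y_j^TGy_j=\frac{\operatorname{tr}(B_iG)}t\le\epsilon .$$

Let $G'$ be the new inverse. Put $\pi_i=1-x^TGx>0$ and $\tau=\zeta^TG\zeta$. For a fixed $v\in\mathbb R^n$, put $\alpha=v^TGx$ and $\beta=v^TG\zeta$. The Woodbury formula for the update $x\zeta^T+\zeta x^T+\zeta\zeta^T$, together with $\zeta^TGx=0$, gives
$$\begin{aligned}v^T(G'-G)v&=\frac{\tau\alpha^2-2\alpha\beta-\pi_i\beta^2}{1+\pi_i\tau}\\&=-2\alpha\beta+\tau\alpha^2-\frac{\pi_i(\tau\alpha-\beta)^2}{1+\pi_i\tau}\\&=-2\alpha\beta-\pi_i\beta^2+\frac{\tau(\alpha+\pi_i\beta)^2}{1+\pi_i\tau}.\end{aligned}$$
Since $\mathbb E\beta=0$, the last two lines yield
$$G-\pi_i\,G\,\mathbb E[\zeta\zeta^T]\,G\ \preceq\ \mathbb EG'\ \preceq\ G+\epsilon\,Gxx^TG. \tag{7}$$
As $G\Lambda G\preceq G$, the left inequality implies
$$\mathbb E\operatorname{tr}(\Lambda G')\ge\operatorname{tr}(\Lambda G)-\epsilon\pi_i. \tag{8}$$

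**The process.** When $u$ columns remain to be replaced, choose one of them uniformly, and use $\epsilon_u=\frac14\sqrt{u/n}$. Note that
$$\sum_{u=1}^n\frac{\epsilon_u}u\le\frac12,\qquad\sum_{u=1}^n\frac1{\epsilon_u}\le8n.$$
Let $x_1,\dots,x_n$ be the images under $\Gamma$ of all current columns. Then
$$\sum_iGx_ix_i^TG\preceq G,\qquad\sum_i(1-x_i^TGx_i)=\operatorname{tr}(\Lambda G),$$
and all summands are nonnegative. Average (7) and (8) over the chosen index. Conditionally on the past, we get
$$\mathbb EG'\preceq\Big(1+\frac{\epsilon_u}u\Big)G,\qquad\mathbb E\operatorname{tr}(\Lambda G')\ge\Big(1-\frac{\epsilon_u}u\Big)\operatorname{tr}(\Lambda G).$$
Iterating proves assertions 1 and 2.

Let $Q_u$ be the average of $\operatorname{tr}(B_iG)$ over the $u$ remaining indices. For $u\ge2$, inequality (7) gives, conditionally on the past,
$$(u-1)\,\mathbb EQ_{u-1}\le\frac1u\sum_i\sum_{l\ne i}\operatorname{tr}\big(B_l(G+\epsilon_uGx_ix_i^TG)\big)\le(u-1+\epsilon_u)Q_u ,$$
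where $i$ and $l$ run over the remaining indices. Since $\sum_{u\ge2}\epsilon_u/(u-1)\le1$, it follows that $\mathbb EQ_u\le eQ_n$ for all $u$. Hence
$$\mathbb E\operatorname{nnz}(A')\le\sum_u\Big(2+\frac{2\,\mathbb EQ_u}{\epsilon_u}\Big)\le2n+16e\,nQ_n .$$
This proves assertion 3. $\square$

*Proof of Proposition 9.* Fix $\Gamma$ satisfying Lemma 11, and let $A$ be admissible. Put
$$w_j=\Big\lceil\sum_i\|a_i\|_1|A_{ji}|\Big\rceil .$$
Then $\sum_jw_j\le n+m$, so $w\in\mathcal W$. Moreover, $\sum_iB_i\preceq(m/\lambda)\Lambda_w$.

Apply Lemma 12 with $\Lambda=\Lambda_w$, and write $\rho=\rho_w(A)$. The matrix $A'$ is always admissible, and $\mathbb E\operatorname{nnz}(A')\le2n+44m\rho/\lambda$. Apply (5) to $(A',w)$ and take expectations. Assertions 1 and 2, with Jensen's inequality, give
$$\sqrt{n\lambda}+\frac\rho2\le C\lambda\operatorname{tr}G_w(A)+C\sqrt{n\log n}+C\sqrt{\frac{\rho\,n\log n}\lambda}$$
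for a universal $C$. The last term is at most $\rho/2+C^2n\log n/(2\lambda)$. So $\rho$ cancels:
$$\sqrt{n\lambda}\le C\lambda\operatorname{tr}G_w(A)+C\sqrt{n\log n}+\frac{C^2n\log n}{2\lambda}.$$
We have $\lambda\ge C_2n^{1/3}(\log n)^{2/3}$. For large $C_2$, the last two terms therefore sum to at most $\frac12\sqrt{n\lambda}$. Finally, $G_w(A)\preceq(\Gamma AA^T\Gamma^T+\lambda I)^{-1}$. $\square$

### 4.3. Conclusion

In each of the two arguments below, we specify $\lambda$ and fix $\Gamma$ satisfying (4) and Proposition 9. We let $E$ be the space with unit ball $K=\operatorname{conv}\{\pm\gamma_j\}$.

*Lower bound in Theorem 1.* Take $\lambda=C_2r_n^2/n$, and put $d=d(E,\ell_1^n)$. There is a basis $y_1,\dots,y_n\in K$ whose dual basis satisfies $\sum_i|\langle v_i,x\rangle|\le d$ on $K$. Averaging over $x=\gamma_j$ and using (4), we get
$$b:=\sum_i|v_i|\le2d.$$
Let $X$ have columns $\sqrt{n|v_i|/b}\;y_i$. Then $X=\Gamma A$ with $A$ admissible, and $\operatorname{tr}(XX^T)^{-1}=b^2/n$. Proposition 9 gives
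$$\frac{4d^2}n\ge c_2\sqrt{\frac n\lambda}\gtrsim \frac n{r_n}.$$
Thus $d\gtrsim n/\sqrt{r_n}=n^{2/3}(\log n)^{-1/6}$. $\square$

*Lower bound in Theorem 2.* Take $\lambda=C_3(r+r_n)^2/n$, where $C_3=\max(C_2,4/c_2^2)$. If $\lambda>n$, then $n/(r+r_n)\lesssim1$ and the claim is trivial.

Otherwise, let $Y$ have columns $y_1,\dots,y_{n-r}\in K$, and suppose $VY=I$ and $|Vx|\le D$ on $K$. Applying (4) to the rows of $V$ gives
$$\|V\|_{\rm HS}^2\le\frac4m\sum_j|V\gamma_j|^2\le4D^2.$$
The pseudoinverse has the least Hilbert–Schmidt norm among left inverses, so $\operatorname{tr}(Y^TY)^{-1}\le4D^2$.

After appending $r$ zero columns, $Y$ has the form $\Gamma A$ with $A$ admissible. Therefore
$$c_2\sqrt{n/\lambda}\le\operatorname{tr}(YY^T+\lambda I)^{-1}\le r/\lambda+4D^2 .$$
By the choice of $C_3$, the term $r/\lambda$ is at most half the left side. Hence $D^2\gtrsim\sqrt{n/\lambda}\gtrsim n/(r+r_n)$. $\square$
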